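# Diameter Computation on Unit Disk Graphs in $O(n^{3/2+\varepsilon})$ Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that the diameter and all eccentricities of an arbitrary unit disk graph, given by its $n$ points, can be computed exactly in expected time $O(n^{3/2+\varepsilon})$ for every constant $\varepsilon>0$. The best previous bound for the diameter was $n^{2-1/18+o(1)}$, by Chan, Chang, Gao, Kisfaludi-Bak, Le, and Zheng (FOCS 2025). At every average degree, our worst-case bound is also smaller than the bound of Bläsius, Schaub, and Wilhelm for random geometric graphs in the square, which is at best $\tilde O(n^{33/19})$. Up to the factor $n^\varepsilon$, it matches the best bound known for planar graphs. If the maximum degree is $n^{o(1)}$, no coordinates are needed.

The result follows from a framework of three properties under which computing all eccentricities reduces to an almost linear number of accesses to a hub labeling. We then show that every unit disk graph, however dense, has such a labeling with access time close to $\sqrt n$.

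## 1 Introduction

The *eccentricity* of a vertex is its largest distance to another vertex, and the *diameter* is the largest eccentricity. One breadth-first search (BFS) per vertex computes both. On general sparse graphs, this is essentially optimal under the Strong Exponential Time Hypothesis [RV13], so it is natural to ask how much an underlying geometry helps. The standard model is the *unit disk graph*, whose vertices are points in the plane and are adjacent if their distance is at most 1. Here a BFS takes $O(n\log n)$ time even if the graph is dense, which gives a baseline of $\tilde O(n^2)$.

Chan, Chang, Gao, Kisfaludi-Bak, Le, and Zheng [CCG+25] were the first to beat this baseline by a polynomial factor. Their exponent is close to 2, and so are those of the known algorithms with constant additive error [CGL24, BJL26]. Bläsius, Schaub, and Wilhelm [BSW26] obtained smaller exponents for random points. On a square with average degree $n^{x}$, they need $\tilde O(n^{\frac32(1+x)}+n^{2-\frac53x})$ time. Their analysis leaves open the case of constant average degree and the case of inputs without coordinates. For planar graphs, work of Cabello [Cab19] and Gawrychowski et al. [GKM+21] has recently led to an $\tilde O(n^{3/2})$ algorithm by Zheng and Prigan [ZP26].

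We show that the exponent $3/2$ can be reached on unit disk graphs with no assumption on the points.

**Theorem 1.** *For every constant $\varepsilon>0$, all eccentricities of a unit disk graph given by $n$ points, and hence its diameter, can be computed in expected time $O(n^{3/2+\varepsilon})$.*

The expectation is only over the choices of the algorithm, and the output is always correct. The table compares the exponents.

| Graph class | Problem | Exponent | Source |
|---|---|---|---|
| unit disk | diameter | $35/18\approx1.944$ | [CCG+25] |
| unit disk | eccentricities | $1.95$ | [CCG+25] |
| pseudodisk | diameter up to $+2$ | $27/14\approx1.929$ | [BJL26] |
| random geometric, square, best degree | diameter | $33/19\approx1.737$ | [BSW26] |
| planar | eccentricities | $1.5$ | [ZP26] |
| **unit disk** | **eccentricities** | $\mathbf{1.5+\varepsilon}$ | Theorem 1 |

The coordinates are used only to find separators and to handle dense spots. This gives a second result, which applies in particular to the components of random geometric graphs in the square with constant average degree.

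**Theorem 2.** *If a unit disk graph of maximum degree $\Delta$ is given by adjacency lists only, all eccentricities can be computed in expected time $O(n^{3/2+\varepsilon}\Delta^{O(1)})$.*

The planar algorithms rely on the fact that two crossing shortest paths can exchange their ends. In a unit disk graph, only one of the two paths is guaranteed to be able to follow the other, and exact distances depend on which one it is. We therefore take a different route, which we state as a general framework.

By simultaneous binary search, it suffices to solve $O(\log n)$ instances of the following *threshold problem*. Every vertex is both a *source* and a *target*, and each target $t$ has an integer deadline $D_t$. A pair $(a,t)$ is *close* if $d(a,t)\le D_t$ and *far* otherwise. The task is to find all targets that occur in a far pair.

A *hub system* is a set of *hubs*, divided into a constant number $L$ of *levels*. Each hub *serves* some sources and some targets, and *misses* the others. We require that a pair is close if and only if some hub serves both of its members.

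A *block* is a product $S'\times T'$ of a set of sources and a set of targets. For a constant $\delta\in(0,1)$, its *cost* is
$$(|S'|+|T'|)\cdot\min\{|S'|,|T'|\}^{\delta}.$$
The block is *source-led* if there is a level on which each $a\in S'$ has a hub that serves $a$ and all of $T'$. *Target-led* blocks are defined symmetrically. A block about which we claim nothing is called *plain*.

Finally, consider a system of sets $X_h$. Its *link graph* joins two elements if they lie in a common set. A *frame* consists of elements $\alpha_1,\alpha_2,\alpha_3,\beta_1,\beta_2,\beta_3$ and nine walks $W_{ij}$ from $\alpha_i$ to $\beta_j$ in the link graph. Each step is assigned a set that contains its two ends. Whenever $i\ne i'$ and $j\ne j'$, the walks $W_{ij}$ and $W_{i'j'}$ must be disjoint, and no set assigned to one may contain an element of the other. Thus a frame is an induced version of $K_{3,3}$.

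The three properties are as follows.

1. **Frame-free misses.** On each level, the sets of sources missed by the hubs form a system without a frame. The same holds for targets.

2. **Few leaders.** For every $\delta$ there are constants $r,K,N_0$ for which the following holds. Let $N\ge N_0$, let $S$ be a set of between $r$ and $N$ sources, and let $T$ be a set of at most $N$ targets. Let $R$ be a random $r$-subset of $S$, and let $T'\subseteq T$ consist of the targets close to all of $R$. With probability at least $1/2$, the set $S\times T'$ can be covered by at most $K$ source-led, target-led, and plain blocks, where the plain blocks have total cost at most $N^{1+\delta}/10$.

3. **$\lambda$-fast access.** The following operations are available on each level, also with sources and targets exchanged.
   - (a) Given a source and $O(1)$ targets, find a hub serving all of them, or report that there is none, in $\tilde O(\lambda)$ time.
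   - (b) Given lists of at most $N$ hubs and $N$ targets, partition the pairs (hub, missed target) into bicliques, in time and total size $\tilde O(N\lambda)$. The size of a biclique is its number of vertices.

**Theorem 3.** *Given a hub system with Properties 1–3, the threshold problem can be solved in expected time $\tilde O(n^{1+\delta}\lambda)$ for every constant $\delta>0$.*

Property 2 asks only that the blocks exist. This matters because their construction uses the planarized drawing of the graph, which may have $\Theta(n^4)$ nodes and is never computed.

**Earlier techniques.** We build on several known ideas.

- The behavior of crossing paths underlies the VC-dimension bound of Chang, Gao, and Le [CGL24].
- Growing balls in interval representation, with the data structure of Lemma 19, is due to Chan et al. [CCG+25]. Orders with few crossings go back to Welzl [Wel88].
- Our sampling arguments follow Clarkson and Shor [CS89], and we recover blocks by exhaustive sampling as in Goldreich, Goldwasser, and Ron [GGR98].
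- Parity arguments for pseudodisk hypergraphs appear in [BPR13].
- Lemma 5 is related to the separator theorems of Lee [Lee17] and of Korhonen and Lokshtanov [KL24], and its use of random root paths resembles [BKL+25].

**Outline.** Section 2 collects notation and known tools. Section 3 presents the algorithm and proves Theorem 3. Section 4 verifies the three properties on unit disk graphs and derives Theorems 1 and 2. Section 5 discusses what remains open.

## 2 Preliminaries

We work on the real RAM. The notation $\tilde O$ hides powers of $\log n$, whose exponents may depend on $\varepsilon$ and $\delta$. We assume that the graph $G$ is connected, and otherwise treat each component separately. We write $d$ for the distance in $G$, $d_P$ for the distance in $G[P]$, and $|xy|$ for the Euclidean distance.

We assume general position. In particular, all edges are shorter than 1 and no three vertices are collinear. This can be enforced symbolically without changing $G$, by shrinking the point set infinitesimally and then perturbing it.

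We use the following known facts.

- A BFS from any set of vertices of a unit disk graph takes $O(n\log n)$ time [CS16].
- In a set system of constant VC-dimension, a sufficiently large constant-size random sample meets every set of measure at least a given constant, with probability as close to 1 as desired [HW87].
- In every generic drawing of $K_{3,3}$ in the plane, the total number of crossings between independent edges is odd [vK33]. A graph without a subdivision of $K_{3,3}$ has at most three times as many edges as vertices [Wag37].
- The upper or lower envelope of $s$ function graphs over intervals, any two of which cross at most once, has $\tilde O(s)$ pieces and can be computed in $\tilde O(s)$ time [SA95].
- In constant dimension, a range tree partitions the points in any box into $\tilde O(1)$ canonical sets, and each point lies in $\tilde O(1)$ canonical sets.

We bound costs as follows. If the sides of some blocks have total size at most $xN$, and each block has a side of size at most $yN$, then their total cost is at most $xy^\delta N^{1+\delta}$.

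## 3 Diameter Algorithm

An *instance of size $N$* is a block $S\times T$ with $|S|,|T|\le N$. Our goal is to cover its far pairs by blocks of total cost at most $N^{1+\delta}/2$ and to recurse on these.

A source-led or target-led block contains no far pair, so we would like to find the blocks of Property 2 and keep only the plain ones. Sampling finds them only approximately, so that each hub misses a small part of its block. Section 3.1 shows how to isolate these errors exactly. Section 3.2 describes the sampling, and Section 3.3 combines the two.

### 3.1 Separators in Frame-Free Systems

Note that a frame-free system stays frame-free when sets or elements are removed.

**Lemma 4.** *A frame-free system has VC-dimension at most 5. If it has at most $N$ elements and all sets have size at most $k$, where $k\ge1$, then its link graph has at most $12kN$ edges.*

*Proof.* Six shattered elements give a frame whose walks have one step each.

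For the second claim, keep each element with probability $p=1/(2k)$. Join two kept elements if they are the only kept elements of some set. A subdivision of $K_{3,3}$ in this graph would be a frame, so the graph has at most $3pN$ edges in expectation. Each edge of the link graph appears in it with probability at least $p^2(1-p)^k\ge p^2/2$. The bound follows. ∎

**Lemma 5.** *Let $\eta\in(0,1/2]$ be constant. Consider a frame-free system with at most $N$ elements whose sets have size at most $\eta N$. One can delete $O(\eta^{1/10}N)$ elements so that all components of the link graph have size at most $\eta^{1/10}N$. The hidden constant is absolute.*

*Given the incidences as a biclique partition of size $M$, such elements can be found with high probability in $\tilde O(M+N)$ time.*

*Proof.* We work in phases. A phase receives a set $U$ of elements and a number $\eta'$ such that $|X_h\cap U|\le\eta'N$ for all $h$. The first phase receives all elements and $\eta'=\eta$. We may assume $\eta'N\ge2$, since otherwise $U$ spans no edge.

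The phase is *final* if $\eta'\le\log^{-5}N$. Let $k=1$ in the final phase and $k=\eta'N/2$ otherwise, and let $\phi=\eta'^{1/10}$. In both cases $\phi^4\log^2(N/k)=O(1)$.

The phase deletes $O(\phi N)$ elements and splits the rest into pairwise non-adjacent parts. These are *finished* parts of size at most $\phi N$, and a *leftover* that meets every set in fewer than $k$ elements. The leftover goes to the next phase, with parameter $\eta'/2$. In the final phase it is empty. As $\phi$ decreases geometrically, this proves the first claim.

*One phase.* First delete all elements whose degree within $U$ exceeds $\Delta=\eta'N/\phi$. By Lemma 4 there are at most $24\phi N$ of them. Then run three rounds of the following procedure.

While some set contains at least $k$ unprocessed elements, take these as a seed. In the final phase, take any single unprocessed element instead. Grow a ball from the seed by BFS among the unprocessed elements, until the next layer has at most $\phi$ times the size of the ball. Delete this layer and set the ball aside. When no seed remains, the unprocessed elements join the leftover.

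This deletes at most $\phi N$ elements. The contributions of different rounds to the leftover are non-adjacent, so each set meets only one of them. A seed is a clique, so each ball has a rooted spanning tree whose root paths have at most $\rho=O(\phi^{-1}\log(N/k))$ elements.

Balls of size at most $\phi N$ are finished, and the others are *heavy*. An element $x$ of a heavy ball is *congested* if more than $\phi N/(20\rho)$ root paths of that ball contain $x$ or a neighbor of $x$. Each root path counts toward at most $\rho(\Delta+1)$ elements. So the total number of congested elements is at most
$$20\rho^2(\Delta+1)/\phi=O\big(\phi^6N\log^2(N/k)\big)=O(\phi N).$$
We delete them. The rest of the heavy balls is the input of the next round.

*The third round has no heavy ball.* Otherwise there are heavy balls $B_1\supseteq B_2\supseteq B_3$ from the three rounds. Let $\alpha_i$ be the root of $B_i$. Choose $\beta_1,\beta_2,\beta_3$ independently and uniformly from $B_3$, and let $W_{ij}$ be the root path of $\beta_j$ in $B_i$.

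Let $i<i'$ and $j\ne j'$, and fix $\beta_{j'}$. The at most $\rho$ elements of $W_{i'j'}$ are not congested in $B_i$. Since $|B_3|>\phi N$, the path $W_{ij}$ contains or is adjacent to one of them with probability at most $1/20$. There are 18 such pairs of paths, so for some choice none of these events occurs. That choice is a frame, a contradiction.

*Running time.* Represent each biclique by an auxiliary vertex. Computing the neighborhood of a set of elements then takes $O(M+N)$ time. So does growing all balls of a round, since each auxiliary vertex is expanded at most once in each direction.

The number of phases, $1/\eta'$, and $\rho$ are all $\tilde O(1)$. A non-final round has $O(1/\eta')$ seeds, each found by one counting pass. It suffices to delete all elements above the degree and congestion thresholds and none below half of these thresholds. By Chernoff bounds, we can do so after computing the neighborhoods of $\tilde O(1)$ random elements and random root paths. ∎

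### 3.2 Candidate Blocks

Let $S$ and $T'$ be as in Property 2, and let $\eta$ be a small constant. Draw random samples $S_0\subseteq S$ and $T_0\subseteq T'$ of sufficiently large constant size. For each level and each $Y\subseteq T_0$, we construct a *candidate* $S_Y\times T_Y$ as follows.

1. Let $S_1$ consist of the sources $a\in S$ for which some hub of this level serves $a$ and all of $Y$. Fix such a hub $h(a)$ for each of them.
2. Let $T_Y$ consist of the targets in $T'$ that are missed by $h(a)$ for at most $\eta^2N$ sources $a\in S_1$.
3. Let $S_Y$ consist of the sources $a\in S_1$ for which $h(a)$ misses at most $\eta N$ targets of $T_Y$.

We construct candidates from the subsets of $S_0$ symmetrically. There are $O(1)$ candidates, and by Property 3 they can be computed in $\tilde O(N\lambda)$ time.

**Lemma 6.** *Fix a source-led or target-led block in $S\times T'$. With probability at least $1-1/(4K)$, some candidate contains all but $\eta N$ of its sources and all but $\eta N$ of its targets.*

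*Proof.* By symmetry, let the block $S^*\times T^*$ be source-led. Consider its level and $Y=T_0\cap T^*$. Then $S^*\subseteq S_1$.

By Property 1 and Lemma 4, the sets of missed targets have constant VC-dimension. So with the stated probability, every hub of this level that serves all of $Y$ misses at most $\eta^4N$ targets of $T^*$. Then the hubs $h(a)$ have at most $\eta^4N^2$ misses in $T^*$, and step 2 loses at most $\eta^2N$ targets of $T^*$. There are at most $\eta^2N^2$ misses in $T_Y$, so step 3 loses at most $\eta N$ sources. ∎

**Lemma 7.** *In $\tilde O(N\lambda)$ time we can cover the far pairs of a candidate by blocks whose total cost is, with high probability, $O(\eta^{\delta/10})N^{1+\delta}$.*

*Proof.* If $(a,t)\in S_Y\times T_Y$ is far, then $h(a)$ misses $t$. Apply Lemma 5 to the sets of targets in $T_Y$ that are missed by the hubs $h(a)$, $a\in S_Y$. Let $Z$ be the set of deleted targets.

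Outside $Z$, the targets missed by $h(a)$ lie in a single component. Assign $a$ to that component, if there is one. Output $S_Y\times Z$, and each component together with the sources assigned to it. The sides have total size $O(N)$, and each block has a side of size $O(\eta^{1/10}N)$. ∎

### 3.3 Putting Everything Together

*Proof of Theorem 3.* Property 3(a) tests in $\tilde O(\lambda)$ time whether a pair is close. If $N$ is below a suitable constant or $|S|<r$, we test all pairs of the instance. Otherwise we repeat the following attempt until it succeeds.

Draw $R$ and test $R\times T$. Report the targets in far pairs, and let $T'$ be the remaining ones. Construct the candidates and apply Lemma 7 to each of them.

Then try every choice of at most $K$ candidates. The *type* of a source or target is the set of chosen candidates that contain it. Order each type arbitrarily and cut it into $O(1/\zeta)$ consecutive *chunks* of size at most $\zeta N$, where $\zeta$ is a small constant. Try every family of at most $K+2$ blocks whose sides are unions of chunks and which cover all pairs outside the chosen candidates. Together with the blocks from Lemma 7 for the chosen candidates, such a family covers all far pairs in $S\times T'$.

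The attempt succeeds if one of these covers has cost at most $N^{1+\delta}/2$. There are $O(1)$ choices, so an attempt takes $\tilde O(N\lambda)$ time.

*An attempt succeeds with probability at least $1/3$.* With this probability, the cover of Property 2 exists, Lemma 6 applies to each of its source-led and target-led blocks, and all applications of Lemma 7 meet their bound. Choose the candidates given by Lemma 6.

The pairs outside these candidates are covered by the plain blocks of Property 2 and by two more blocks. One consists of the at most $K\eta N$ lost sources and all targets, and the other of all sources and the at most $K\eta N$ lost targets. For sufficiently small $\eta$, these two blocks cost at most $N^{1+\delta}/10$. So do the blocks from Lemma 7 together.

It remains to align these at most $K+2$ blocks with the chunks. Permuting vertices within a type does not change the set of pairs to be covered. So we may assume that, within each type, the vertices that belong to the same blocks are consecutive. Each side of a block is then a union of at most $2^{2K+2}$ intervals. Rounding outward to chunks adds at most $2^{2K+3}\zeta N$ vertices to it. For sufficiently small $\zeta$, this raises the total cost by at most $N^{1+\delta}/10$. The resulting cover has cost at most $\frac{4}{10}N^{1+\delta}$.

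*Recursion.* We cut a block with sides $p\le q$ into at most $(p+q)/p$ instances of size $p$. The sizes $N_i$ of the new instances thus satisfy $\sum_iN_i^{1+\delta}\le N^{1+\delta}/2$. Starting from the block of all pairs, the sizes of all instances that ever occur sum to at most $2n^{1+\delta}$. This gives the running time. No far pair is discarded unless its target has been reported, whatever the random choices are. ∎

## 4 Analysis on Unit Disk Graphs

We first describe the ideas behind the three properties.

**Property 1.** We measure time along the edges of the drawing so that, of two walks that meet, the earlier one can follow the later one. As a result, the paths from two hubs to vertices that only one of them serves are disjoint. A parity argument turns this into the absence of frames.

**Property 2.** For each target, we walk back toward its farthest sampled source until a second sampled source takes over. This defines a curve between these two sources. Most other sources reach this curve early enough to follow it to the target. For a fixed pair of sampled sources, the curves do not cross, which reduces the situation to one-dimensional orders.

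**Property 3.** Hubs lie on separators made of grid cells. A cell with $w$ points behaves like about $\sqrt w$ separator vertices, because the sets of its points that are closest to other vertices resemble regions bounded by curves with few crossings.

**Outline.** Sections 4.1 and 4.2 define clocks and hubs. Sections 4.3 to 4.5 prove the properties, and Section 4.6 derives the running times.

### 4.1 Walks and Clocks

Draw $G$ with straight edges, and let $\mathcal N(G)$ be the plane graph obtained by adding a node at each crossing. We call its edges *arcs*. For a node $x$, let $\hat x$ be a nearest vertex of $G$, and let $\nu(x)=|x\hat x|$.

A walk in $\mathcal N(G)$ from $x$ to $y$ of Euclidean length $s$ is a *stage* if $\nu(x)+s+\nu(y)<1$. In this case $\hat x$ and $\hat y$ are equal or adjacent. Since $\nu$ is 1-Lipschitz, every subwalk of a stage is a stage. Every edge of $G$ is a stage, and hence so is every arc.

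The *weight* of a walk is the least number of stages into which it can be cut. It is invariant under reversal and is attained by cutting greedily. By the above, $d(a,t)$ is the least weight of a walk from $a$ to $t$.

Let a walk start at a vertex at an integer time $k$. Suppose that its last greedy stage starts at $c$, has length $s$, and is preceded by $i$ stages. The *clock* of the walk is $k+i+\nu(c)+s$. The empty walk has clock $k$. Rounding the clock up gives $k$ plus the weight.

**Lemma 8.** *If two walks end at the same node with clocks $\tau\le\tau'$, then this inequality is preserved when the same walk is appended to both.*

*Proof.* Appending an arc $xy$ changes $\tau$ to $\tau+|xy|$ if $\tau-\lfloor\tau\rfloor+|xy|+\nu(y)<1$. Otherwise it changes $\tau$ to $\lfloor\tau\rfloor+1+\nu(x)+|xy|$, which is larger. This rule is monotone among clocks with the same integer part. If $\lfloor\tau\rfloor<\lfloor\tau'\rfloor$, we use that every clock at $x$ has fractional part at least $\nu(x)$. The new value of $\tau$ is then at most $\lfloor\tau\rfloor+1+\nu(x)+|xy|\le\tau'+|xy|$. ∎

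Let all sources start at time 0, and let $\tau_a(x)$ be the least clock of a walk from $a$ to $x$. These values can have many ties, which we break consistently.

**Lemma 9.** *For each source $a$ there is a tree of paths $\pi(a,x)$ with clocks $\tau_a(x)$, and there is a total order on the pairs $(a,x)$, with the following properties. Write $a<_xa'$ if $(a,x)$ precedes $(a',x)$.*

1. *The order increases along each path $\pi(a,x)$.*
2. *If $a<_xa'$, then $\tau_a(x)\le\tau_{a'}(x)$.*
3. *If $y$ lies on $\pi(a,x)$ and $a'<_ya$, then $a'<_xa$.*

*Proof.* Run Dijkstra's algorithm for all sources with one queue of pairs $(a,x)$. This is valid by Lemma 8. Break ties between clocks in favor of the entry whose parent pair was settled first, and order the pairs by when they are settled. The first two claims are immediate.

For the third, it suffices to consider the parent $y$ of $x$. When $(a',y)$ is settled, it offers an entry for $(a',x)$. By Lemma 8, this entry precedes the one that $(a,y)$ later offers for $(a,x)$. ∎

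### 4.2 Hubs

Fix a grid of side length $1/100$. We use the word *cell* both for a grid square and for the clique of vertices in it. The next lemma is a weighted form of the ring separator of Smith and Wormald [SW98].

**Lemma 10.** *Let $U$ be a connected union of cells with $w$ vertices. In $\tilde O(w)$ time we can find a union of cells $M\subseteq U$ such that all components of $U\setminus M$ have at most $0.99w$ vertices. The cells $C\subseteq U$ that contain a vertex of $M$ or a neighbor of one satisfy $\sum_C\sqrt{|C|}=O(\sqrt w)$.*

*Proof.* Take a smallest dyadic square of $s\times s$ cells that contains at least $w/100$ vertices of $U$. If $s\le1000$, let $M$ consist of these vertices.

Otherwise, the concentric square of side $3s$ consists of 36 dyadic squares of side $s/2$, so it contains at most $0.36w$ vertices of $U$. By Cauchy–Schwarz, its cells satisfy $\sum\sqrt{|C|}\le3s\sqrt w$. Between the two squares there are $\Omega(s)$ disjoint rings that are 400 cells wide. For one of them the sum is $O(\sqrt w)$. Let $M$ consist of the vertices of $U$ in the middle half of this ring. ∎

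We define *regions* on $L=\lfloor1/\varepsilon\rfloor+1$ levels, where a region of level $\ell$ has at most $n^{1-\ell\varepsilon}$ vertices. The only region of level 0 is $V(G)$. In a region $P$ of level $\ell$, we apply Lemma 10 repeatedly until no component has more than $n^{1-(\ell+1)\varepsilon}$ vertices. Let $M_P$ be the set of removed vertices. The remaining components are regions of level $\ell+1$.

The vertices of $M_P$ have *level* $\ell$, and a node $x$ has the level of $\hat x$. Thus the regions of level $\ell$ are the components formed by the vertices of level at least $\ell$.

The *hub cells* of $P$ are its cells that contain a vertex of $M_P$ or a neighbor of one. Lemma 10 is applied $O(n^\varepsilon\log n)$ times within $P$. So the hub cells of $P$ satisfy
$$\sum_C\sqrt{|C|}=\tilde O(\lambda),\qquad\text{where }\lambda=n^{1/2+\varepsilon}.\tag{1}$$

A *hub* of level $\ell$ is a triple $(P,u,k)$, where $P$ is a region of level $\ell$, the vertex $u$ lies in a hub cell of $P$, and $k$ is an integer. It serves the sources $a\in P$ with $d_P(a,u)\le k$ and the targets $t\in P$ with $k+d_P(u,t)\le D_t$. Clearly, a pair served by a common hub is close.

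Call a walk from a source $a$ to a target $t$ *timely* if its weight is at most $D_t$.

**Lemma 11.** *Let $W_0$ be a walk from a source to a node $y$ of level $\ell$. There is a hub of level $\ell$ that serves both ends of every timely walk that begins with $W_0$ and has only nodes of level at least $\ell$. The same holds for timely walks that end with a given walk from $y$ to a target.*

*Proof.* Suppose that such a timely walk $W$ from $a$ to $t$ exists. Consecutive nodes of $W$ have equal or adjacent nearest vertices. So all these vertices lie in the region $P$ with $\hat y\in M_P$.

Let the last greedy stage of $W_0$ start at $c$, and let $i$ stages precede it. If $W_0$ is empty, let $c=a$ and $i=0$. Then $\hat c$ is equal or adjacent to $\hat y$, so it lies in a hub cell of $P$. The greedy cutting of $W$ begins with the same $i$ stages. Hence $d_P(a,\hat c)\le i$ and $d_P(\hat c,t)\le D_t-i$, and the hub $(P,\hat c,i)$ works.

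For the second claim, reverse the walks and use the hub $(P,\hat c,D_t-i)$. ∎

Applying the lemma to a node of least level on a shortest path shows that every close pair has a common hub. We have thus defined a hub system.

### 4.3 Frame-Free Misses

The following criterion will be used twice.

**Lemma 12.** *Consider a set system and a plane graph. Suppose that each element $a$ has a node $p_a$, and each set $X_h$ has a port, which is a node or an arc. For each $a\notin X_h$, let $\pi_{h,a}$ be a path from $p_a$ to a node of this port. Suppose that $\pi_{e,c}$ and $\pi_{f,a}$ are node-disjoint whenever $a\in X_e\setminus X_f$ and $c\in X_f\setminus X_e$. Then the system is frame-free.*

*Proof.* Attach a private leaf to $p_a$ for each element $a$, and let the paths of $a$ start at this leaf. For $c,d\notin X_e$, let $W_e(c,d)$ be the walk between their leaves formed by $\pi_{e,c}$, by $\pi_{e,d}$, and by the port arc if the two paths end at different nodes.

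Suppose that there is a frame. For each step $ab$ with assigned set $X_e$, draw a curve $\sigma$ in general position between the leaves of $a$ and $b$. We can arrange that $\sigma$ crosses every walk $W_e(c,d)$ an even number of times. To see this, extend all paths $\pi_{e,c}$ to a fixed node of the port. Pulling a thin loop of $\sigma$ around the leaf of $c$ changes the crossing parity with the path of $c$ and with no other path. So all these parities can be made even.

Now take steps $ab$ and $cd$ of two walks $W_{ij}$ and $W_{i'j'}$ with $i\ne i'$ and $j\ne j'$. Let $X_e,X_f$ be their sets and $\sigma,\sigma'$ their curves. Then $a,b\in X_e\setminus X_f$ and $c,d\in X_f\setminus X_e$, so $W_e(c,d)$ and $W_f(a,b)$ are disjoint.

The closed curves $\sigma\cup W_f(a,b)$ and $\sigma'\cup W_e(c,d)$ cross an even number of times. By construction, $\sigma$ crosses $W_e(c,d)$ evenly and $\sigma'$ crosses $W_f(a,b)$ evenly. Hence $\sigma$ crosses $\sigma'$ evenly.

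Concatenating the curves along the nine walks gives a drawing of $K_{3,3}$ in which all independent edges cross evenly. This is impossible. ∎

**Lemma 13.** *The hub system has Property 1.*

*Proof.* Fix a level. Take disjoint copies of $\mathcal N(G[P])$ for its regions $P$, and an isolated node for each vertex outside these regions. The port of a hub $(P,u,k)$ is $u$. For each target it serves, take a shortest path from $u$ in $G[P]$ and start it at time $k$.

Suppose that the path from a hub $e$ to a target $c$ meets the path from a hub $f$ to a target $a$. Then both hubs belong to the same region. By Lemma 8, the path with the smaller clock at the meeting node can follow the other one without delay. So $e$ serves $a$ or $f$ serves $c$, and Lemma 12 applies.

For sources, the argument is the same with start time $-k$ and deadline 0. ∎

### 4.4 Few Leaders

Let $S$, $T$, $R$, and $T'$ be as in Property 2, with $r\ge2$. For a target $t$, let $s_1$ be the last source of $R$ in the order $<_t$. By Lemma 9, the nodes of $\pi(s_1,t)$ at which $s_1$ is last in $R$ form a suffix of this path. The suffix does not contain the node $s_1$, where $s_1$ is first.

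Let $z$ be the first node of the suffix and $z^-$ its predecessor. Among the sources of $R$ that come after $s_1$ at $z^-$, let $s_2$ be the last one at $z$. Thus
$$s_1<_{z^-}s_2\qquad\text{and}\qquad s_2<_zs_1.$$
The *conflict set* of $t$ is
$$X_t=\{a\in S: s_1\le_{z^-}a\ \text{ and }\ s_2\le_za\}.$$

**Lemma 14.** *The conflict sets form a frame-free system. For $N\ge r$, each has expected size at most $4N/r$.*

*Proof.* We apply Lemma 12 with the arc $z^-z$ as the port of $X_t$. For $a\notin X_t$, take the path $\pi(a,z^-)$ if $a<_{z^-}s_1$. Otherwise $a<_zs_2$, and we take $\pi(a,z)$.

Suppose that the path of $a$ for a target $t$ meets the path of $c$ for a target $t'$ at a node $y$, and say $c<_ya$. By Lemma 9, $c$ also precedes $a$ at the end of the path of $a$. Hence $c\notin X_t$. This verifies the hypothesis of Lemma 12.

For the size, note that $X_t\cap R=\{s_1,s_2\}$. Removing any other source from the sample leaves $s_1$, $z$, and $s_2$ unchanged. So in a set $R'$ of $r+1$ sources, at most two sources $a$ lie in the conflict set defined by $R'\setminus\{a\}$. A random source outside $R$ therefore lies in $X_t$ with probability at most $2/(r+1)$. The expected size is at most $2+2N/(r+1)\le4N/r$. ∎

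The targets of $T'$ with the same ordered pair $(s_1,s_2)$ form a *bundle*. We now cover the pairs that are not in conflict.

**Lemma 15.** *Fix a bundle and constants $\gamma,\gamma'\in(0,1/2]$, and let $N$ be sufficiently large. The pairs $(a,t)$ with $t$ in the bundle and $a\notin X_t$ can be covered by a constant number of source-led, target-led, and plain blocks. The plain blocks have total cost*
$$O\big(L\gamma^\delta+L^2\gamma'^\delta/\gamma\big)N^{1+\delta}.$$

*Proof.* **Meridians.** A target $t$ of the bundle has two *legs*, namely $\pi(s_1,z^-)$ and $\pi(s_2,z)$. Together with the arc $z^-z$, they form a path from $s_1$ to $s_2$. By Lemma 9, $s_1$ precedes $s_2$ on all first legs, and $s_2$ precedes $s_1$ on all second legs. So the legs of the bundle lie in two disjoint trees.

Each leg extends to a *route* to $t$, by going to $z$ and then following $\pi(s_1,t)$. Since $d(s_1,t)\le D_t$, Lemma 8 gives the following.

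> (∗) If a walk from a source reaches a node $x$ of a leg of $t$ with clock at most $\min\{\tau_{s_1}(x),\tau_{s_2}(x)\}$, then continuing along the route makes it timely.

Thicken each node to a closed disk, its *patch*, such that two patches share a boundary segment if their nodes are adjacent and are disjoint otherwise. We draw a walk as a curve that visits the patches of its nodes in order.

As the legs lie in two disjoint trees, the $s_1$–$s_2$ paths of the targets can be drawn as curves that are disjoint except at their common ends. After a homeomorphism of the sphere, these curves are meridians, with north pole in the patch of $s_1$ and south pole in the patch of $s_2$. Use further meridians to divide the sphere into at least two and at most $O(1/\gamma)$ closed *sectors*, each containing the meridians of at most $\gamma N$ targets.

**Traversals.** Call a node *valid* for a source $a$ if $a$ precedes both $s_1$ and $s_2$ there. By Lemma 9, the valid nodes form a subtree of the tree of $a$ that contains its root, unless $a\in\{s_1,s_2\}$. This subtree avoids the nodes $s_1$ and $s_2$. If $a\notin X_t$, then $z^-$ or $z$ is valid for $a$, so a valid patch meets the meridian of $t$.

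Glued along the tree arcs, the valid patches form a simply connected set that avoids the poles. So longitude lifts to a continuous real function on this set. Follow the tree from $a$ to a point of least longitude and to a point of greatest longitude. Together, these two curves meet every meridian that a valid patch meets.

Cut both curves whenever they enter a node whose level is smaller than all previous ones. This gives at most $2L$ *sections*. The level of a section is the level of its first node.

A sector is *critical* for $a$ if it contains a point of least or greatest longitude of a section. There are $O(L)$ such sectors. For each sector, we form a plain block from its targets and the sources for which it is critical. These blocks have total cost $O(L\gamma^\delta)N^{1+\delta}$.

If a sector is not critical for $a$ and a section meets it, then a part of that section runs through the sector from one boundary meridian to the other. Fix one such *traversal* $g_a$. From now on, fix a sector, a direction (east or west), and a level $\ell$. Consider the sources whose traversals have this direction and level, and the targets of this sector.

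**Uncrossing.** Put the traversals in general position, so that they are simple and cross only inside patches. For each source $a$, define a new curve $g_a^*$ as follows. Start along $g_a$. At a crossing of two traversals in the patch of $x$, continue along the one whose source is later in $<_x$.

Consider the pair formed by the source of the current traversal and the current node. By Lemma 9, this pair moves forward in the total order whenever it changes. So $g_a^*$ never returns to a point, and it ends on the opposite boundary of the sector. Two such curves coincide after they first meet.

Follow the tree of $a$ to the start of $g_a$, and then follow $g_a^*$. This walk has only nodes of level at least $\ell$. Along $g_a^*$, its clock is at most that of the source of the current traversal, by Lemma 8 and induction. Since traversals use only valid nodes, (∗) applies wherever $g_a^*$ meets the meridian of a target.

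Order the sources from north to south by the starting points of their traversals. For a target $t$, let $x(a,t)$ be the node at the northernmost point where $g_a^*$ meets the meridian of $t$. If $a'$ comes after $a$, then $g_{a'}^*$ never enters the part of the sector strictly north of $g_a^*$. Hence, as $a$ runs through the order, $x(a,t)$ moves monotonically along the $s_1$–$s_2$ path of $t$.

**Choosing hubs.** Label the pair $(a,t)$ with the leg that contains $x(a,t)$ and with the least level $\ell'$ on the route from $x(a,t)$ onward. Along each leg, $\ell'$ is monotone. So for fixed $t$, the label changes at most $2L$ times in the order of the sources.

Apply Lemma 11 to the timely walk given by (∗).

- If $\ell'\ge\ell$, use the prefix that ends at the first node of the section containing $g_a$. This gives a hub of level $\ell$ that serves $a$ and $t$ and does not depend on $t$.
- If $\ell'<\ell$, use the suffix of the route that starts at its last node of level $\ell'$. This gives a hub of level $\ell'$ that serves $a$ and $t$ and depends only on $t$ and the label.

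Cut the order into $O(1/\gamma')$ batches of at most $\gamma'N$ sources. For a batch and a label, take the targets that have this label with every source of the batch. With the batch, they form a source-led or target-led block. The targets whose label changes within the batch form a plain block with it.

Each target lies in at most $2L$ of these plain blocks, so their total cost is $O(L\gamma'^\delta)N^{1+\delta}$. Summing over the $O(L/\gamma)$ choices of sector, direction, and level completes the proof. ∎

**Lemma 16.** *The hub system has Property 2.*

*Proof.* By Lemma 14 and Markov's inequality, with probability at least $1/2$ there are at most $8N/\sqrt r$ targets with $|X_t|>N/\sqrt r$. With all sources, they form one plain block.

Apply Lemma 5 with $\eta=r^{-1/2}$ to the other conflict sets, and let $Z$ be the set of deleted sources. Merge the components into $O(r^{1/20})$ groups of size $O(r^{-1/20}N)$. Assign each of these targets to a group that contains $X_t\setminus Z$. As further plain blocks, take $Z\times T'$ and each group with its targets.

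All pairs with $a\in X_t$ are now covered, at total cost $O(r^{-\delta/20})N^{1+\delta}$. Cover the remaining pairs by applying Lemma 15 to the at most $r^2$ bundles. Choose first $r$ large, then $\gamma$ small, and then $\gamma'$ small. The plain blocks then cost at most $N^{1+\delta}/10$, and the number of blocks is constant. ∎

### 4.5 Fast Access

Fix a region $P$ and a hub cell $C$ with $w$ vertices. In this section, all distances are taken in $G[P]$.

The *depth* of a vertex or a vertex set is its distance from $C$. Since $C$ is a clique, the distance from $v$ to any $u\in C$ is the depth of $v$ or one more. Let $A(v)$ be the set of those $u$ for which it equals the depth. It suffices to represent the sets $A(v)$.

For $v\notin C$ and a cell $Q$, let $A_Q(v)$ consist of the first vertices of those shortest $C$–$v$ paths whose second vertex lies in $Q$. Then $A(v)$ is the union of $O(1)$ sets $A_Q(v)$.

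If every point of the square $Q$ is within distance 1 of every point of the square $C$, then $A_Q(v)$ is empty or equal to $C$, and one BFS from $Q$ tells which. Otherwise we call $Q$ *remote*, and the two squares are more than $0.97$ apart. A remote cell differs from $C$ in its row or its column. Up to Lemma 20, we assume that $Q$ lies in a higher row, and we sort $C$ by $x$-coordinate. The other cases are symmetric.

#### 4.5.1 Few Alternations

A *lens* $\Lambda$ is a vertex set of positive depth that is cut out by the intersection of two closed disks, of radii at most $1$ and at most $1/100$. Every lens is a clique, and every single vertex outside $C$ is a lens. Let $A_Q(\Lambda)$ be the union of the sets $A_Q(v)$ over the vertices $v\in\Lambda$ of least depth.

**Lemma 17.** *Let $\Lambda,\Lambda'$ be lenses, and let $A=A_Q(\Lambda)$ and $A'=A_Q(\Lambda')$. There are no ten vertices of $C$ that, in $x$-order, lie alternately in $A\setminus A'$ and $A'\setminus A$.*

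*Proof.* We first note a geometric fact.

> (∗∗) Let $v_1,v_3\in\Lambda$, and let an edge $yy'$ meet the segment $v_1v_3$. If $|yv_1|>1$ and $|yv_3|>1$, then $y'\in\Lambda$.

Indeed, suppose that $y'$ lies outside one of the disks of $\Lambda$, with center $o$ and radius $\rho\le1$. The affine function $p\mapsto(|py|^2-1)-(|po|^2-\rho^2)$ is positive at $v_1$ and $v_3$ and non-positive at $y$ and $y'$. So the two segments are disjoint.

Now suppose that the ten vertices exist. For each of them, fix a path witnessing its membership in $A$ or $A'$. We select four of them, $u_1,u_3\in A\setminus A'$ and $u_2,u_4\in A'\setminus A$, with indices in $x$-order. Let $v_i$ be the end of the path of $u_i$.

If the lenses have different depths, any such selection will do. If they have the same depth, no path ends in both lenses. Split the ten vertices into five consecutive pairs. For each pair, record a disk of $\Lambda'$ that excludes the end of its first path and a disk of $\Lambda$ that excludes the end of its second path. Two pairs have the same record, and we select them. The radical axis of the two recorded disks then separates the segment $v_1v_3$ from $v_2v_4$.

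Join each $u_i$ to the bottom side of $C$ by a vertical segment. The vertical segments and paths of $u_1$ and $u_3$, together with the *chord* $v_1v_3$, form a curve. So do those of $u_2$ and $u_4$ with the chord $v_2v_4$.

The first edge of each path points upward. All other edges and the chords avoid the square $C$, since they have length at most 1 and their ends are more than $0.97$ away from it. So the two curves meet the bottom side only at their ends, from above and in alternating order. They must therefore intersect.

In each of the following cases, the intersection shows that some $u_i$ lies in both $A$ and $A'$. Note that all vertices of depth 1 on the four paths lie in $Q$.

*A first edge meets a vertical segment.* Say the edge $u_2v$ passes below $u_1$. As $v$ is higher than $u_1$, we get $|u_1v|\le1$. So $u_1\in A'$.

*Two path edges meet.* Let them be $yy'$, with depths $i,i+1$, and $pp'$, with depths $j,j+1$, where $i\le j$. By the triangle inequality,
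$$|yp'|+|py'|\le2\qquad\text{and}\qquad|yp|+|y'p'|\le2.$$
If $i=j$, the first inequality gives an edge $yp'$ or $py'$. If $i<j$, the second gives an edge $yp$ or $y'p'$, and hence $j=i+1$. In both cases, one path can switch to the other without a detour.

*A path edge meets a chord.* Say the edge $yy'$ of the path of $u_2$, with depths $i,i+1$, meets $v_1v_3$. Let $j$ be the depth of $\Lambda$.

- Let $i<j$. By (∗∗), $y$ is adjacent to $v_1$ or $v_3$, or else $y'\in\Lambda$. Either way $j=i+1$ and $u_2\in A$.
- Let $i\ge j$. By (∗∗), $y'$ is adjacent to $v_1$ or $v_3$, or else $y\in\Lambda$. In the first case $i=j$, and $u_1$ or $u_3$ lies in $A'$. In the second case, either $i=j$ and $u_2\in A$, or $i=j+1$ and the edge $v_1y$ shows $u_1\in A'$.

*The chords meet.* By our selection, the lenses then have different depths, say $\Lambda$ has the smaller one. The vertices $v_1$ and $v_2$ are adjacent, so $u_1\in A'$. ∎

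#### 4.5.2 Staircases

A *slab* is a dyadic interval of the $x$-order of $C$, and $C$ itself counts as a slab. Let $\prec$ be a second order on $C$. An *ascent* of a set $A$ in a slab $I$ is a pair $u\prec u'$ of $\prec$-consecutive vertices of $I$ with $u\notin A$ and $u'\in A$. If there is none, then $A\cap I$ is a $\prec$-prefix of $I$. Let $\operatorname{asc}(A)$ be the total number of ascents over all slabs.

**Lemma 18.** *Fix a probability distribution on sets $A_Q(\Lambda)$, and draw $m=\lceil\sqrt w\rceil$ samples from it. Define $\prec$ lexicographically: of two vertices, the one contained in the first sample that distinguishes them comes first. With high probability, the expectation of $\operatorname{asc}(A)$ under the distribution is $\tilde O(\sqrt w)$.*

*Proof.* Fix one of the $O(\log w)$ slab sizes. The *$j$-pattern* of a vertex is the set of the first $j$ samples that contain it. We claim that, over all slabs of this size, only $O(j^2)$ consecutive pairs have $j$-patterns that are incomparable under inclusion.

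Sweep $C$ in $x$-order while maintaining a list of the $j$ samples. At each vertex, stably move the samples that contain it to the front. Its pattern is then a prefix of the list. By Lemma 17, any two samples are exchanged $O(1)$ times, so the sweep consists of $O(j^2)$ adjacent transpositions. Each transposition changes one prefix.

Within a slab, call a pattern *new* if it is not a prefix of the list at the start of the slab. There are $O(j^2)$ new patterns over all slabs. Of two incomparable patterns, at least one is new. Vertices with the same $j$-pattern are contiguous in $\prec$, so each pattern of a slab occurs in at most two incomparable consecutive pairs. This proves the claim.

For a consecutive pair $u\prec u'$, let $p$ be the probability that a random set contains $u'$ but not $u$. With high probability, for all pairs and all $j\le m$, the inequality $p\ge c\log n/j$ implies that one of the first $j$ samples is such a set. Here $c$ is a large constant. The first sample that distinguishes the two vertices contains $u$ and not $u'$, so their $j$-patterns are then incomparable.

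Hence only $O(j^2)$ consecutive pairs have $p\ge c\log n/j$. Summing over the powers of two $j\le m$ gives
$$\sum p\le\sum_jO(j^2)\cdot O(\log n/j)+w\cdot O(\log n/m)=O(\sqrt w\log n).\qquad∎$$

The next lemma is essentially the interval cover structure of Chan et al. [CCG+25]. We include a proof of the version we need.

**Lemma 19.** *Suppose we are given "parents" in a disk of radius $1/100$, each with a subset of $\{1,\dots,w\}$ written as a list of intervals, and "children" in one cell. For every child, we can compute the union of the sets of its adjacent parents, as a list of maximal intervals. The time is $\tilde O(n^\varepsilon)$ times the total size of input and output.*

*Proof.* If all parents are adjacent to all children, this is trivial. Otherwise the two groups are far apart compared to their diameters. Rotate so that the parents lie above the children. A child is then adjacent to a parent exactly if it lies on or above the parent's lower unit semicircle. Any two of these semicircles cross at most once.

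Build a tree of degree $\lceil n^\varepsilon\rceil$ and constant depth on $\{1,\dots,w\}$. Store each input interval at $O(n^\varepsilon)$ canonical tree nodes. Let $F_I$ be the lower envelope of the semicircles stored at the tree node $I$, or $+\infty$ if there are none. At a leaf, let $F_I^+=F_I^-=F_I$. At an inner node, with $J$ ranging over the tree nodes directly below $I$, let
$$F_I^+=\min\{F_I,\max_JF_J^+\},\qquad F_I^-=\min\{F_I,\min_JF_J^-\}.$$
Each tree level increases the total number of pieces by a factor $\tilde O(1)$. So all these functions can be computed within the time bound.

For a child, search from the root. If it lies on or above $F_I^+$, report all of $I$. If it lies below $F_I^-$, discard $I$. Otherwise descend. We descend only from tree nodes that contain both a member and a non-member of the answer, and there are $O(1)$ of these per output interval. ∎

A *staircase* for a set $A\subseteq C$ is a partition of $C$ into $\tilde O(\sqrt w)$ slabs, together with an order in which $A$ is a prefix of each of these slabs.

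**Lemma 20.** *In expected time $\tilde O(n^\varepsilon|P|\sqrt w)$, we can compute staircases for all sets $A_Q(v)$ that use $O(\log n)$ different orders in total.*

*Proof.* For a vertex $v$ of depth $i\ge2$, intersect its unit disk with the circumscribed disk of each nearby cell. Keep the resulting lenses of depth $i-1$. Then $A_Q(v)$ is the union of their $O(1)$ sets $A_Q(\Lambda)$.

Let $\mathcal F$ list the $O(|P|)$ sets $A_Q(\cdot)$ of all these lenses and of all vertices outside $C$. Any one of these sets can be computed in $\tilde O(|P|)$ time by a BFS from the lens.

Apply Lemma 18 to the following distribution. With probability $1/2$, choose a uniform member of $\mathcal F$. Otherwise choose the set of a uniform vertex that has no staircase yet. In the resulting order, a set $A$ consists of at most $\operatorname{asc}(A)+1$ intervals. So $\mathcal F$ has $\tilde O(|P|\sqrt w)$ intervals in total.

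Compute all sets of $\mathcal F$ by increasing depth with Lemma 19. For the vertices of $Q$, the parents are the vertices of $C$ with their singleton sets. For greater depths, use one call per depth, cell, and nearby circumscribed disk. The parents are the vertices of the previous depth in that disk. Each vertex takes part in $O(1)$ calls.

By Markov's inequality, at least half of the vertices without a staircase have $\operatorname{asc}(A_Q(v))=\tilde O(\sqrt w)$. For each of these, start with the slab $C$ and split every slab that has an ascent. Pass the interval list to the two halves by binary search. This yields a staircase in $\tilde O(\sqrt w)$ time. After $O(\log n)$ repetitions, all vertices have one. ∎

#### 4.5.3 Boxes

For each remote cell $Q$, we compute staircases with vertical slabs if $Q$ is in a different row than $C$. We compute staircases with horizontal slabs if it is in a different column.

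Consider all orders used in these staircases, together with the orders by $x$, $y$, $x+y$, and $x-y$. A *box* is a subset of $C$ defined by $O(1)$ interval constraints in these $O(\log n)$ orders. We build a range tree for each of the $\tilde O(1)$ relevant choices of orders.

**Lemma 21.** *Given $O(1)$ vertices of $P$, we can partition $C$ into $\tilde O(\sqrt w)$ boxes on which their distances are constant, and report these distances, in $\tilde O(\sqrt w)$ time.*

*Proof.* A given vertex that lies in $C$ only requires a box of its own. It remains to make $O(1)$ sets $A_Q(v)$ with remote $Q$ constant on each box.

If all these sets have staircases with slabs of the same direction, we overlay the slabs. In each resulting slab, every set is described by one interval constraint, and $O(1)$ boxes suffice. The difficulty is that *column sets*, for which $Q$ is in the column of $C$, have only vertical slabs, while *row sets* have only horizontal slabs.

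The two diagonal lines through a vertex $u\in C$ define an upper, a lower, a left, and a right closed cone. Let $A$ be a column set, say with $Q$ above $C$. Moving from $u$ by $(\xi,\zeta)$ with $|\xi|\le\zeta\le1/100$ changes the squared distance to any point of $Q$ by at most
$$2\zeta^2+0.02\,\zeta-1.94\,\zeta\le0.$$
So if $u\in A$, then $A$ contains all vertices of $C$ in the upper cone. If $u\notin A$, it contains none in the lower cone. In the same way, a row set $A'$ is constant on the left or the right cone.

Two membership tests at $u$ thus identify two neighboring cones, with $A$ constant on one and $A'$ constant on the other. Their union is a diagonal halfplane. We cut it off as two boxes and continue with the remaining rectangle in the coordinates $x\pm y$.

We choose $u$ as follows. Take the middle half of the remaining vertices by $x+y$, and among these the median by $x-y$. This can be done by binary search in a range tree, and each step then removes at least a quarter of the remaining vertices. We obtain $O(\log w)$ boxes, on each of which $A$ or $A'$ has a known constant value.

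Overlay these partitions for all pairs of a column set and a row set. This gives $\tilde O(1)$ boxes. On each of them, all column sets or all row sets have known constant values. The remaining sets have staircases of a common direction, and we finish as in the first case. ∎

**Lemma 22.** *After preprocessing in expected time $\tilde O(n^{3/2+2\varepsilon})$, the hub system has Property 3 with $\lambda=n^{1/2+\varepsilon}$.*

*Proof.* Build the above structures for all regions and their hub cells. The regions of one level are disjoint, so the time bound follows from (1) and Lemma 20.

For (a), a hub can exist only if the given vertices lie in a common region $P$ of the given level. Apply Lemma 21 to each hub cell of $P$. Look for a vertex $u$ in a box on which $d_P(a,u)+d_P(u,t)\le D_t$ holds for all given pairs $(a,t)$. If there is one, return $(P,u,d_P(a,u))$, or $(P,u,D_t-d_P(u,t))$ when the roles are exchanged. By (1), this takes $\tilde O(\lambda)$ time.

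For (b), build range trees on the given hubs of each cell, with $k$ as an additional coordinate. For a given vertex, apply Lemma 21 to each hub cell of its region. Within a box, the hubs that miss the vertex are determined by a threshold on $k$, so they form $\tilde O(1)$ canonical sets. The hubs of all other regions also miss it, and they form two intervals when the hubs are sorted by region. Each canonical set, together with the vertices that use it, is one biclique. The total size is $\tilde O(N\lambda)$. ∎

### 4.6 Computing the Diameter

*Proof of Theorem 1.* By Lemmas 13, 16, and 22, Theorem 3 applies for any deadlines. With $\delta=\varepsilon$, the preprocessing and the $O(\log n)$ threshold problems take expected time $\tilde O(n^{3/2+2\varepsilon})$. Replacing $\varepsilon$ by $\varepsilon/3$ gives the theorem. ∎

*Proof of Theorem 2.* The proofs of Properties 1 and 2 use the drawing only in the analysis. They apply to any choice of the separators $M_P$, as long as hubs are placed at the vertices of $M_P$ and at their neighbors in $P$.

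A cell has at most $\Delta+1$ vertices. So by Lemma 10, every connected induced subgraph with $w$ vertices has a cut with $O(\Delta^{3/2}\sqrt w)$ edges and at least a third of the vertices on each side, provided that $w$ exceeds a constant. The randomized algorithm of Khandekar, Rao, and Vazirani [KRV09] then finds a cut with a constant fraction of the vertices on each side and $O(\log^2n)$ times as many edges, in $\tilde O(\Delta w+w^{3/2})$ time.

Use the ends of the cut edges in place of Lemma 10. Each region then has $\tilde O(\lambda)$ hub vertices, where $\lambda=n^{1/2+\varepsilon}\Delta^{O(1)}$. Run a BFS in the region from each of them and store the distances. This gives Property 3 as in Lemma 22, with single vertices as boxes, and Theorem 3 applies. ∎

## 5 Conclusion

We have shown that all eccentricities of a unit disk graph can be computed in expected time $O(n^{3/2+\varepsilon})$, regardless of its density and its diameter. The exponent $3/2$ comes entirely from the construction of the hub system and its access time, since Theorem 3 adds only a factor $n^{\delta}$ to a linear number of accesses. A faster implementation of Property 3 would therefore improve the running time directly. We do not prove a lower bound.

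Three limitations remain. First, the exhaustive search in Section 3.3 makes the constants very large, and the algorithm is not meant to compete with heuristics in practice. Second, Theorem 2 does without coordinates only at a cost polynomial in the maximum degree. Third, Lemmas 12 and 15 use the topology of the plane, so our results do not cover the torus, which is also studied in [BSW26]. It would be interesting to know whether a version of Properties 1 and 2 holds on other surfaces.

## References

- [BJL26] M. de Berg, B. M. P. Jansen, J. S. K. Lamme. Single-source shortest paths and almost exact diameter in pseudodisk graphs. arXiv:2604.23171, 2026.
- [BKL+25] É. Bonnet, T. Korhonen, H. Le, J. Li, T. Masařík. Separator theorem for minor-free graphs in linear time. arXiv:2512.01587, 2025.
- [BPR13] S. Buzaglo, R. Pinchasi, G. Rote. Topological hypergraphs. In *Thirty Essays on Geometric Graph Theory*, 2013.
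- [BSW26] T. Bläsius, A. Schaub, M. Wilhelm. Diameter computation on (random) geometric graphs. arXiv:2603.16684, 2026.
- [Cab19] S. Cabello. Subquadratic algorithms for the diameter and the sum of pairwise distances in planar graphs. *ACM Trans. Algorithms*, 2019.
- [CCG+25] T. M. Chan, H.-C. Chang, J. Gao, S. Kisfaludi-Bak, H. Le, D. W. Zheng. Truly subquadratic time algorithms for diameter and related problems in graphs of bounded VC-dimension. FOCS 2025. arXiv:2510.16346.
- [CGL24] H.-C. Chang, J. Gao, H. Le. Computing diameter+1 in truly subquadratic time for unit-disk graphs. arXiv:2401.12881, 2024.
- [CS16] T. M. Chan, D. Skrepetos. All-pairs shortest paths in unit-disk graphs in slightly subquadratic time. ISAAC 2016.
- [CS89] K. L. Clarkson, P. W. Shor. Applications of random sampling in computational geometry, II. *Discrete Comput. Geom.*, 1989.
- [GGR98] O. Goldreich, S. Goldwasser, D. Ron. Property testing and its connection to learning and approximation. *J. ACM*, 1998.
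- [GKM+21] P. Gawrychowski, H. Kaplan, S. Mozes, M. Sharir, O. Weimann. Voronoi diagrams on planar graphs, and computing the diameter in deterministic $\tilde O(n^{5/3})$ time. *SIAM J. Comput.*, 2021.
- [HW87] D. Haussler, E. Welzl. ε-nets and simplex range queries. *Discrete Comput. Geom.*, 1987.
- [KL24] T. Korhonen, D. Lokshtanov. Induced-minor-free graphs: separator theorem, subexponential algorithms, and improved hardness of recognition. SODA 2024.
- [KRV09] R. Khandekar, S. Rao, U. Vazirani. Graph partitioning using single commodity flows. *J. ACM*, 2009.
- [Lee17] J. R. Lee. Separators in region intersection graphs. ITCS 2017.
- [RV13] L. Roditty, V. Vassilevska Williams. Fast approximation algorithms for the diameter and radius of sparse graphs. STOC 2013.
- [SA95] M. Sharir, P. K. Agarwal. *Davenport–Schinzel Sequences and Their Geometric Applications*. Cambridge University Press, 1995.
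- [SW98] W. D. Smith, N. C. Wormald. Geometric separator theorems and applications. FOCS 1998.
- [vK33] E. R. van Kampen. Komplexe in euklidischen Räumen. *Abh. Math. Sem. Univ. Hamburg*, 1933.
- [Wag37] K. Wagner. Über eine Erweiterung eines Satzes von Kuratowski. *Deutsche Math.*, 1937.
- [Wel88] E. Welzl. Partition trees for triangle counting and other range searching problems. SoCG 1988.
- [ZP26] D. W. Zheng, D. Prigan. Faster planar diameter using pseudoline envelopes. arXiv:2611.05019, 2026.
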